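\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{openproblem}[theorem]{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\ADV}{\mathrm{ADV}^{\pm}}
\allowdisplaybreaks

\title{Tight lifting of quantum query complexity\\ to bounded-round quantum communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a lossless, round-preserving query-to-communication lifting theorem for bounded-round quantum protocols. Let $f$ be any function or relation on $n$ bits, and let $\IP_b$ be inner product on $b=\Omega(n\log n)$ bits. An entanglement-assisted protocol for $f\circ\IP_b$ with $r$ messages and quantum information cost $I$ can be simulated exactly by $r+1$ rounds of parallel quantum queries, making $O((I+rn\log b)/b)$ queries in expectation. For every partial Boolean $f$, this determines the round-communication tradeoff of $f\circ\IP_b$ up to constant factors. For information cost we obtain the leading constant. If the number of messages grows with $b$ and is $o(b/\log b)$, then the quantum information complexity of $f\circ\IP_b$, divided by $b$, tends to exactly half the general adversary bound of $f$ as the error vanishes.
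\end{abstract}

\tableofcontents

\section{Introduction}

We show that, for a long enough inner product gadget, bounded-round quantum communication and bounded-round quantum query complexity are the same measure.

Given $f$ on $n$ bits, the problem $f\circ\IP_b$ gives each player $n$ blocks of $b$ bits and asks for the value of $f$ on the $n$ blockwise inner products. Buhrman, Cleve and Wigderson \cite{BCW98} showed how to turn a quantum query algorithm into a protocol, at a cost of two messages and $O(b+\log n)$ qubits per query. A \emph{lifting theorem} says that no protocol does substantially better than such a simulation. For randomized computation, lifting theorems were proved by G\"o\"os, Pitassi and Watson \cite{GPW17} and, for inner product, by Chattopadhyay et al.\ \cite{CFK21}.

Disjointness suggests what a quantum lifting theorem should say about rounds. Searching $n$ items in $r\le\sqrt n$ rounds takes $\Theta(n/r)$ queries \cite{Zal99}, and without a round bound disjointness takes $\Omega(\sqrt n)$ qubits \cite{Raz03}. For $r$ messages, Jain, Radhakrishnan and Sen \cite{JRS03} proved the bound $\Omega(n/r^2)$. Braverman, Garg, Ko, Mao and Touchette \cite{BGK15} used quantum information complexity \cite{Tou15} to reach $\tilde\Omega(n/r)$, and Yao and Zhou \cite{YZ26} recently removed the logarithms. So for search, the two tradeoffs agree.

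For general $f$, the standard tool lifts approximate degree \cite{She11,SZ09}. It does not see rounds, and approximate degree can be exponentially smaller than the quantum query complexity $Q(f)$ \cite{AB23}. The measure that does characterize $Q(f)$ is the general adversary bound $\ADV(f)$ \cite{HLS07,Rei09,LMR11}. Anshu, Ben-David and Kundu \cite{ABK21} studied the lifting of adversary bounds, and noted that no lifting theorem was known even for the positive-weight bound with a large gadget. With a constant-size gadget, they proved an $r$-round lower bound of $\tilde\Omega(\mathrm{CAdv}(f)/r^2)$, where $\mathrm{CAdv}$ is the classical adversary bound.

Our main result is a simulation that loses neither queries nor rounds. In the next two statements, $b\ge c\,n\log 2n$ for a large absolute constant $c$.

\smallskip\noindent
{\bf Theorem A.} (Theorem~\ref{thm:main}, rephrased) {\em Let $\Pi$ be an $r$-message protocol on inputs to $\IP_b^n$, with arbitrary prior entanglement and quantum information cost $I$. There is a quantum algorithm with $r+1$ rounds of parallel queries that, on every $z\in\{0,1\}^n$, samples exactly the output of $\Pi$ on a random input with inner products $z$. Its expected number of queries is $O((I+rn\log b)/b)$.}
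\smallskip

Information cost is at most communication cost, and the theorem applies equally to partial functions, relations and sampling tasks. Write $Q^{p\parallel}(f)$ for the number of rounds needed to compute $f$ with $p$ queries per round.

\smallskip\noindent
{\bf Theorem B.} (Corollary~\ref{cor:comm}, rephrased) {\em Let $f$ be a partial Boolean function. A protocol for $f\circ\IP_b$ with $r$ messages and $C$ qubits implies $Q^{p\parallel}(f)=O(r)$ for $p=\lceil C/(br)\rceil$. Conversely, $Q^{p\parallel}(f)=r$ gives a protocol with $2r$ messages and $O(brp)$ qubits. Moreover, every protocol with at most $bQ(f)/(c\,n\log b)$ messages uses $\Omega(bQ(f))$ qubits.}
\smallskip

Thus every parallel query lower bound becomes a round-communication tradeoff. For example, the bounds of Jeffery, Magniez and de Wolf \cite{JMW17} show that lifted $k$-sum on $N$ numbers needs $\Omega(bN/r^{1/k})$ qubits with $r=o(N^{k/(k+1)})$ messages. This is optimal up to the factor $\log N$ lost in writing the numbers in binary.

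For information cost, even the constant factor is preserved. Let $QIC^r(\cdot,\eps)$ be the prior-free $r$-message quantum information complexity with error $\eps$.

\smallskip\noindent
{\bf Theorem C.} (Theorem~\ref{thm:exact}, rephrased) {\em For every partial Boolean function $f$, and every $r=r(b)$ with $r\to\infty$ and $r=o(b/\log b)$,
\[
\lim_{\eps\to0^+}\ \lim_{b\to\infty}\ \frac{QIC^{r}(f\circ\IP_b,\eps)}{b}=\frac{\ADV(f)}{2}.
\]}

The limit is $n/2$ for parity and $\sqrt n/2$ for OR. In general it is the value of a semidefinite program.

\smallskip
The results have two restrictions. The gadget has length $\Omega(n\log n)$, so they do not imply the bounds for disjointness itself. Also, each message is in effect charged an extra $n\log b$ qubits. This charge is harmless for the simulation of \cite{BCW98}, and for protocols with any fixed polynomial number of messages once $b$ is a large enough polynomial. It does make the bound trivial for protocols that send a very large number of very short messages. We therefore do not settle tight lifting for protocols with unrestricted interaction.

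\section{Proof overview and discussion}

\paragraph{High-level strategy.} Fix Bob's block $y_j$, and put Alice's block in uniform superposition over the strings whose inner product with $y_j$ is $z_j$. In the Fourier basis her state is essentially
\[
\tfrac{1}{\sqrt2}\bigl(\ket{\bot}+(-1)^{z_j}\ket{y_j}\bigr).
\]
This view of inner product goes back to Cleve, van Dam, Nielsen and Tapp \cite{CDNT98}. It places $z_j$ in the relative phase between a branch where Alice knows $y_j$ and a branch where she does not. As in lower bounds based on entanglement spread \cite{HW03}, reading such a phase should be costly. We need a version of this idea that treats all $n$ phases separately. The proof has two parts.

\begin{enumerate}
\item After each message, we choose a measurement with outcome $S_t\subseteq[n]$ on the memory of the player \emph{who has just spoken}. We call it a \emph{label}. The initial label $S_0$ is the set of blocks that Alice knows. The query algorithm maintains the state of the protocol multiplied by $(-1)^{z\cdot S_t}$. At the start, this product is independent of $z$. The next local operation commutes with $S_t$, because it belongs to the other player, and so does the next label. Hence one phase query to the set $S_t\triangle S_{t+1}$ advances the simulation by one message. This works exactly, whatever the later labels are.

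\item We choose the labels so that consecutive ones nearly agree. Both players' labels should describe the set of blocks that Alice knows. To make this notion sharp, we reveal some random linear hashes of each $y_j$, in the spirit of pinning arguments \cite{Mon08}. Alice's label guesses $y$ and checks each block against one more hash. Bob's label tests whether the next hash is still coherent on his side, by guessing a conjugate variable. The two guessing problems are dual \cite{Ren11}, so one lemma compares both error probabilities with conditional entropies. The probability of disagreement on block $j$ is then bounded by a conditional mutual information, up to small errors. A chain rule sums these terms to the information in the message divided by $b$.
\end{enumerate}

No label is ever measured during the simulation. The errors in the second part therefore only add queries, and do not accumulate in the state.

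\subsection*{Discussion and open problems}

The charge of $n\log b$ per message has two sources. Some blocks lie close to the threshold between known and unknown. Also, the register that purifies $z$ belongs to neither player. Both costs are paid each time the label changes sides.

\begin{openproblem}
Does Theorem C hold with no bound on the number of messages?
\end{openproblem}

\begin{openproblem}
Does Theorem B hold with $b=O(\log n)$?
\end{openproblem}

\section{Preliminaries}

\subsection{Quantum information theory}

All spaces are finite-dimensional, and $\log$ is in base $2$. We write $H(\cdot|\cdot)$ and $I(\cdot\,;\cdot|\cdot)$ for conditional von Neumann entropy and conditional mutual information. We use the chain rule, data processing, and the bounds $0\le I(P;Q|M)\le2\log\dim Q$. For a pure state on $ABCR$,
\begin{equation}\label{eq:pure}
I(C;R|A)=I(C;R|B)=H(C|A)+H(C|B).
\end{equation}

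For $\sigma\succeq0$ and Hermitian $M,M'$ supported on the support of $\sigma$, put
\[
\ip{M}{M'}_\sigma=\int_0^\infty\Tr\bigl[M(\sigma+\tau)^{-1}M'(\sigma+\tau)^{-1}\bigr]\,d\tau .
\]
Then $\ip{M}{\sigma}_\sigma=\Tr M$, and $\ip{M}{M'}_\sigma$ is the derivative of $\Tr M\ln(\sigma+\lambda M')$ at $\lambda=0$. The map $\sigma\mapsto\ip{M}{M}_\sigma$ is nonincreasing in the semidefinite order, and it is convex by a theorem of Lieb \cite{Lie73}. (For singular $\sigma$, add a multiple of the identity and let it tend to zero.)

Let $\{\sigma_v\}$ be positive semidefinite operators with sum $\sigma$. Their \emph{logarithmic measurement}, a variant of the pretty good measurement due to Beigi and Tomamichel \cite{BT23}, has elements
\[
M_v=\int_0^\infty(\sigma+\tau)^{-1}\sigma_v(\sigma+\tau)^{-1}\,d\tau .
\]
We complete it by giving a uniformly random outcome on the kernel of $\sigma$. If $\Tr\sigma=1$, it identifies $v$ with probability $\sum_v\ip{\sigma_v}{\sigma_v}_\sigma$. When classical information about $v$ is given, we apply the measurement to the operators consistent with that information.

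The element $M_v$ is linear in $\sigma_v$. So \emph{applying a function to the outcome gives, on the support of $\sigma$, the logarithmic measurement for that function of $v$}. This is why a single measurement can serve all $n$ blocks.

\subsection{Quantum communication model}

The players share an arbitrary pure state and send messages $C_1,\dots,C_r$ alternately. Message $C_t$ is produced by a local isometry $U_t$. The receiver of the last message applies an isometry $U_{r+1}$ and measures the output. The communication cost is $QCC(\Pi)=\sum_t\log\dim C_t$. For an input distribution $\nu$ purified by a register $R$, the quantum information cost \cite{Tou15} is
\[
QIC(\Pi,\nu)=\frac12\sum_{t=1}^r I(C_t;R\,|\,\text{memory of the receiver of }C_t).
\]
It does not depend on the purification, and it is at most $QCC(\Pi)$. By \eqref{eq:pure}, either player's memory may be used in the conditioning.

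Let $f$ be a function or relation with domain $D\subseteq\{0,1\}^n$. An input to $f\circ\IP_b$ is \emph{valid} if its vector of inner products lies in $D$. We let $QIC^r(f\circ\IP_b,\eps)$ be the infimum of $\sup_\nu QIC(\Pi,\nu)$ over protocols with at most $r$ messages and error at most $\eps$ on every valid input. Here $\nu$ ranges over distributions on valid inputs. Unspecified errors are $1/3$.

\subsection{Quantum query model}

A \emph{round} of queries applies $O_z\ket T=(-1)^{z\cdot T}\ket T$, where $T\subseteq[n]$ and $z\cdot T=\sum_{j\in T}z_j$. Rounds are separated by isometries independent of $z$. An algorithm is \emph{$p$-parallel} if it only uses sets with $|T|\le p$. This is the usual model, written with phase queries. Let $Q^{p\parallel}(f)$ be the least number of rounds in a $p$-parallel algorithm for $f$, and let $Q(f)=Q^{1\parallel}(f)$.

\begin{definition}[following \cite{BY23}]
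The \emph{cost} of an algorithm on $z$ is the sum, over its rounds, of the expectation of $|T|$ in the state just before the query. The \emph{Las Vegas complexity} $LV_\eps(f)$ is the infimum of the maximum cost on $D$, over algorithms for $f$ with error at most $\eps$.
\end{definition}

A finite random mixture of algorithms is an algorithm, and its cost is the average cost.

For Boolean $f$, the bound $\ADV(f)$ is the largest norm of a real symmetric $D\times D$ matrix $\Gamma$ such that $\Gamma_{zz'}=0$ whenever $f(z)=f(z')$, and $\|\Gamma\circ\Delta_j\|\le1$ for all $j$. Here $\Delta_j$ is the indicator matrix of $z_j\ne z'_j$. We use two known facts.
\begin{itemize}
\item \cite{HLS07} Let $\Gamma$ be feasible, with unit eigenvector $a$ of eigenvalue $\|\Gamma\|$. The final states $\phi_z$ of an algorithm with error $\eps\le1/2$ satisfy $|\sum_{z,z'}\Gamma_{zz'}a_za_{z'}\ip{\phi_z}{\phi_{z'}}|\le2\sqrt{\eps(1-\eps)}\,\|\Gamma\|$.
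\item \cite{Rei09} There are vectors $v_{z,j}$ with $\sum_j\|v_{z,j}\|^2\le\ADV(f)$ for all $z\in D$, and $\sum_{j:z_j\ne z'_j}\ip{v_{z,j}}{v_{z',j}}=1$ whenever $f(z)\ne f(z')$.
\end{itemize}

\section{Properties of guessing and of Las Vegas complexity}

\subsection{Guessing from hashes}

Call an element of $\F^w$ a \emph{symbol}, and let $q=2^w$. The next lemma says that the number of random symbols needed to identify a string is controlled by its conditional entropy, with only an additive loss. Its first step is the convexity argument of Beigi and Gohari \cite{BG14}.

\begin{lemma}\label{lem:guess}
Let $V$ be a random string of $K$ symbols with quantum side information $E$. Let $G$ be an independent, uniformly random invertible linear map on $\F^{Kw}$. Let $\eps_i$ be the probability, averaged over $G$, that the logarithmic measurement fails to identify $V$ from $E$ and the first $i$ symbols of $GV$. Then
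\[
\sum_{i=0}^{K-1}\eps_i\le2+\frac{H(V|E)}{w}.
\]
\end{lemma}

\begin{proof}
Let $\sigma_v$ be the state of $E$ given $V=v$, multiplied by $\Pr[V=v]$, and let $\sigma=\sum_v\sigma_v$. Let $N_v$ be the sum of $\sigma_{v'}$ over all $v'\ne v$ such that $Gv'$ and $Gv$ share their first $i$ symbols. Then $\E_GN_v\preceq q^{-i}\sigma$. By convexity and monotonicity,
\[
1-\eps_i=\E_G\sum_v\ip{\sigma_v}{\sigma_v}_{\sigma_v+N_v}\ge\sum_v\ip{\sigma_v}{\sigma_v}_{\sigma_v+q^{-i}\sigma}.
\]
So $\eps_i\le g(q^{-i})$, where $g(\lambda)=1-\sum_v\ip{\sigma_v}{\sigma_v}_{\sigma_v+\lambda\sigma}$ is nondecreasing. Since $\ip{\sigma_v}{\sigma_v+\lambda\sigma}_{\sigma_v+\lambda\sigma}=\Tr\sigma_v$,
\[
g(\lambda)=\lambda\varphi'(\lambda)\ge0,\qquad\text{where}\quad\varphi(\lambda)=\sum_v\Tr\sigma_v\ln(\sigma_v+\lambda\sigma).
\]
Using operator monotonicity of the logarithm and $\sigma_v+\sigma\preceq2\sigma$, we get
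\[
\ln q\sum_{i\ge1}g(q^{-i})\le\int_0^1g(\lambda)\frac{d\lambda}{\lambda}
\le\sum_v\Tr\sigma_v\bigl(\ln(2\sigma)-\ln\sigma_v\bigr)=\bigl(1+H(V|E)\bigr)\ln2 .
\]
Divide by $\ln q=w\ln2$ and add $\eps_0\le1$.
\end{proof}

\subsection{Las Vegas complexity}

The material in this subsection is essentially due to Belovs and Yolcu \cite{BY23}. We prove the forms we need.

\begin{lemma}\label{lem:cat}
Let $\xi$ and $\tau_z$ be unit vectors, and let $v_z$ be vectors with a query register, such that
\begin{equation}\label{eq:gram}
1-\ip{\tau_z}{\tau_{z'}}=\ip{v_z}{v_{z'}}-\ip{O_zv_z}{O_{z'}v_{z'}}\qquad(z,z'\in D).
\end{equation}
For each $M$, some $M$-round circuit maps $(\sum_{i=1}^M\ket i\xi)\oplus v_z$ to $(\sum_{i=1}^M\ket i\tau_z)\oplus v_z$ for all $z\in D$. Each query acts only on the second summand, which at that moment equals $v_z$.
\end{lemma}

\begin{proof}
By \eqref{eq:gram}, the families $\xi\oplus O_zv_z$ and $\tau_z\oplus v_z$ have the same Gram matrix. Hence a fixed unitary maps the first to the second. In round $i$, query the second summand, and apply this unitary to it and to the $i$-th component of the first summand.
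\end{proof}

\begin{lemma}\label{lem:worst}
Suppose that an $r$-round algorithm has cost at most $W$ on $D$. For every integer $p\ge1$ and every $\gamma>0$, some $p$-parallel algorithm with at most $4\gamma^{-2}\min\{W,\,r+W/p\}$ rounds has the same output distribution on $D$, up to total variation distance $\gamma$.
\end{lemma}

\begin{proof}
Split each queried set into $\lceil|T|/p\rceil$ pieces of size at most $p$, followed by empty sets, and query the pieces in turn. Let $\xi$ and $\tau_z$ be the initial and final states. Let $v_z$ be the direct sum, over the new rounds, of the part of the state that queries a nonempty set. Then $\|v_z\|^2\le\Lambda:=\min\{W,r+W/p\}$, and \eqref{eq:gram} holds by telescoping.

If $\Lambda=0$, no query is needed. Otherwise put $M=\lceil4\Lambda/\gamma^2\rceil$, and run the circuit of Lemma~\ref{lem:cat} on $M^{-1/2}\sum_i\ket i\xi\oplus0$. The result is within $2\sqrt{\Lambda/M}\le\gamma$ of $M^{-1/2}\sum_i\ket i\tau_z\oplus0$. The first query acts on the zero vector and can be omitted.
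\end{proof}

\begin{lemma}\label{lem:adv}
For every partial Boolean function $f$ and $0<\eps\le1/2$,
\[
\tfrac12\bigl(1-2\sqrt{\eps(1-\eps)}\bigr)\ADV(f)\le LV_\eps(f)\le\tfrac12\ADV(f).
\]
\end{lemma}

\begin{proof}
Assume that $f$ is not constant. For the lower bound, take an optimal $\Gamma$, with sign chosen so that $\|\Gamma\|$ is an eigenvalue, and track $\sum\Gamma_{zz'}a_za_{z'}\ip{\phi_z}{\phi_{z'}}$ through the algorithm. It starts at $\|\Gamma\|$. Conjugation by $\mathrm{diag}((-1)^{z\cdot T})$ changes $\Gamma$ by at most $2|T|$ in norm, by the triangle inequality over $j\in T$. So the tracked quantity changes in total by at most twice the maximum cost. Now apply the fact from \cite{HLS07}.

For the upper bound, let $\Lambda=\ADV(f)/2$ and
\[
v_z=2^{-1/2}\sum_j\ket{\{j\}}\otimes v_{z,j}\otimes\ket{f(z)\oplus z_j}.
\]
Then $\|v_z\|^2\le\Lambda$, and \eqref{eq:gram} holds with $\tau_z=\ket{f(z)}$. We first prepare
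\[
(M+\Lambda)^{-1/2}\Bigl(\sum_{i=1}^M\ket i\xi\ \oplus\ v_z\ \oplus\ \sqrt{\Lambda-\|v_z\|^2}\,\ket\bot\Bigr).
\]
To do so, on a branch of weight $\eta=\Lambda/(M+\Lambda)$, learn $z$ by querying a uniform superposition of all sets, create the last two summands, and erase $z$ with a second such query. This costs $n\eta$. The circuit of Lemma~\ref{lem:cat} then costs at most $\Lambda$ and gives $f(z)$ with error at most $\eta$. Let $M\to\infty$.
\end{proof}

\section{From protocols to query algorithms}\label{sec:sim}

Fix $\delta\in(0,1]$ and $b\ge2$, and assume that $b\ge c\,n\log b/\delta^2$ for a large absolute constant $c$. Set
\[
w=\lceil\log b\rceil,\qquad q=2^w,\qquad L=\lfloor(b-2)/w\rfloor,\qquad K=\lfloor\delta L/20\rfloor,\qquad N=L-K-1 .
\]
For large $c$ we have $N\ge K\ge1$, $\ e^{n/K}\le1+\delta/4$ and $Nw\ge(1-\delta/10)b$. Hence
\begin{equation}\label{eq:par}
\frac{(1+1/K)^n}{Nw}\le\frac{1+\delta}{b},\qquad\frac1K+\frac1q=O\Bigl(\frac{\log b}{\delta b}\Bigr).
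\end{equation}

\subsection{The input distribution}

For $\alpha_j,\beta_j\in\F$ and $x_j,y_j\in\F^{Lw}$, give Alice the block $(\alpha_j,1,x_j)$ and Bob the block $(1,\beta_j,y_j)$, both padded with zeros. Their inner product is $\alpha_j+\beta_j+x_j\cdot y_j$. Let $\nu_z$ be uniform on the inputs of this form with inner products $z$. This distribution is symmetric between the players.

Fix a protocol $\Pi$. By adding an empty message if necessary, assume that Bob speaks first, and let $r'\le r+1$ be the resulting number of messages. We run $\Pi$ on $\nu_z$ coherently, as follows. Let $\psi_z^0$ be the players' shared state tensored with
\begin{equation}\label{eq:init}
\bigotimes_{j=1}^n\ 2^{-(Lw+1)/2}\sum_{\beta_j,y_j}\ket{y_j}_Y\ket{\beta_j}_{Y_0}\otimes
\frac{\ket{0,0}_X+(-1)^{z_j+\beta_j}\ket{1,y_j}_X}{\sqrt2}.
\end{equation}
Hadamard gates on $X$ turn the last factor into the uniform superposition of all $(\alpha_j,x_j)$ with $\alpha_j+\beta_j+x_j\cdot y_j=z_j$. At the start of her first operation, Alice applies these gates and writes her input for $\Pi$, controlled on $X$. At the start of his first operation, Bob writes his input, controlled on $YY_0$. The protocol does not touch $X$, $Y$ or $Y_0$ again. Its output is distributed as that of $\Pi$ on $\nu_z$.

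Let $\psi_z^t$ be the state while message $t$ is in transit. Its registers are $Y$, the message $C$, Alice's memory $A$ (which includes $X$), and Bob's memory $B$ (which includes $Y_0$ but not $Y$). Every operation of Bob is controlled on the value $y$ of $Y$, and no operation of Alice involves $Y$.

\subsection{Labels}

Choose independent, uniformly random invertible linear maps $G_1,\dots,G_n$ on $\F^{Lw}$. Write $G_jy_j=(u_{j,1},\dots,u_{j,L})$ as a string of symbols. Independently choose $s$ uniformly in $\{0,\dots,N-1\}$ and $m$ uniformly in $\{1,\dots,K\}^n$, and put
\[
\ell=s\one+m .
\]
Here $\one$ is the all-ones vector, and $\one_j$ will denote the $j$-th unit vector. Note that $\ell_j+2\le L$. For an integer vector $\lambda$, let $u_{\le\lambda}$ be the list of all $u_{j,i}$ with $i\le\lambda_j$. In the rest of this section $G$ and $\ell$ are fixed.

\begin{definition}\label{def:label}
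A \emph{label} is a measurement whose outcome is a subset of $[n]$. An \emph{Alice label} acts on $A$ and is controlled on $u_{\le\ell+\one}$. A \emph{Bob label} acts on $YB$, and its elements commute with the projectors onto the values of $u_{\le\ell+\one}$. The \emph{initial label} $S_0$ is the Alice label that measures $X$ in \eqref{eq:init} and returns the set of $j$ whose first bit is $1$.
\end{definition}

\begin{lemma}\label{lem:sim}
For $t=1,\dots,r'$, let $S_t$ be any label of the sender of message $t$, acting on the memory that the sender retains. There is an $r'$-round query algorithm whose output on each $z$ is distributed as the output of $\Pi$ on $\nu_z$. Its cost on $z$ is
\[
\sum_{t=1}^{r'}\E\,|S_{t-1}\triangle S_t|,
\]
where the $t$-th term refers to measuring both labels on $\psi_z^t$.
\end{lemma}

\begin{proof}
Realize each $S_t$ with $t\ge1$ as a projective measurement $\{P^t_S\}$, using a private ancilla in state $\ket0$. Carry out this dilation separately for each value of $u_{\le\ell+\one}$, so that the properties in Definition~\ref{def:label} are preserved. The label $S_0$ is already projective. Put
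\[
D_t=\sum_S(-1)^{z\cdot S}P_S^t,\qquad\text{so that }D_t^2=1 .
\]
The projectors of $S_{t-1}$ commute with those of $S_t$, since one is an Alice label and the other is a Bob label. They also commute with $U_t$, which is an operation of the other player.

The algorithm maintains $D_t\psi_z^t$, with all ancillas understood to be appended to $\psi^t_z$ in state $\ket0$. By \eqref{eq:init}, $D_0\psi_z^0$ is independent of $z$, so it can be prepared without queries. Applying $U_t$ to $D_{t-1}\psi_z^{t-1}$ gives $D_{t-1}\psi_z^t$. It remains to apply
\[
D_tD_{t-1}=\sum_{S,S'}(-1)^{z\cdot(S\triangle S')}P_S^{t-1}P_{S'}^t .
\]
To do this, compute $S\triangle S'$ coherently into the query register, apply $O_z$, and uncompute. Since $D_{t-1}$ commutes with both measurements, the distribution of the queried set is the same as on $\psi_z^t$.

Finally, apply $U_{r'+1}$ and measure the output. Both steps belong to the last receiver and commute with $D_{r'}$. So $D_{r'}$ does not affect the output distribution.
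\end{proof}

\section{Bounding the number of queries}\label{sec:cost}

Fix a distribution $\mu$ on $\{0,1\}^n$, and let
\[
\Psi^t=\sum_z\sqrt{\mu(z)}\,\ket z_Z\,\psi_z^t .
\]
We choose the labels according to $\mu$. In entropies, the lowercase letters $y$ and $u_{j,i}$ denote outcomes of measuring $Y$. Probabilities and expectations include $G$ and $\ell$.

\subsection{The choice of labels}

\paragraph{Alice's label.} Suppose that Alice sends message $t$. Let $\rho_y$ be the state of $A$ in $\Psi^t$ given $y$, multiplied by the probability of $y$. Given $u_{\le\ell}$, apply the logarithmic measurement of the operators $\rho_y$ consistent with it, obtaining a guess $\hat y$. Put $j\in S_t$ if and only if symbol $\ell_j+1$ of $G_j\hat y_j$ equals $u_{j,\ell_j+1}$. This is an Alice label.

\paragraph{Bob's label.} Suppose that Bob sends message $t$, and let $\omega$ be the state of $YB$ in $\Psi^t$. For an array of symbols $e=(e_{j,i})$, let $\chi_e$ be the diagonal operator $(-1)^{\sum_{j,i}e_{j,i}\cdot u_{j,i}}$ on $Y$. Let $\mathcal E$ be the group of arrays with $e_{j,i}=0$ for $i>\ell_j+2$. Apply the logarithmic measurement of the uniform ensemble $\{\chi_e\omega\chi_e:e\in\mathcal E\}$, obtaining $\hat e$. Put $j\in S_t$ if and only if $\hat e_{j,\ell_j+2}\ne0$.

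The average state of this ensemble commutes with every $\chi_e$, $e\in\mathcal E$. Hence the measurement is covariant:
\begin{equation}\label{eq:cov}
\chi_eM_{\hat e}\chi_e=M_{\hat e+e}.
\end{equation}
The label does not depend on the entries $\hat e_{j,i}$ with $i\le\ell_j+1$. So its elements commute with every $\chi_e$ supported on those entries, and it is a Bob label.

\subsection{Consecutive labels nearly agree}

Fix $t\ge1$ and consider $\Psi^t$. One of $S_{t-1},S_t$ is an Alice label, which we call $S^A$, and the other is a Bob label $S^B$. The operation $U_t$ does not change the state from which $S_{t-1}$ was defined. Indeed, Alice's operations preserve the state of $YB$, and Bob's preserve the joint state of $y$ and $A$. We may therefore regard both labels as defined from $\Psi^t$.

For a register $E\in\{A,ACZ\}$ and a fixed vector $\lambda$, let
\[
h_j(E,\lambda)=\E_G\,H(u_{j,\lambda_j+1}\,|\,E,u_{\le\lambda})\in[0,w].
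\]

\begin{lemma}\label{lem:alice}
$\Pr[j\notin S^A]\le\E\,h_j(A,\ell)/w+2/K$.
\end{lemma}

\begin{proof}
Suppose first that $S^A=S_0$. After tracing out $Y_0$ in \eqref{eq:init}, Alice's $j$-th register is an equal mixture of $\ket{0,0}$ and $\ket{1,y_j}$, independently for each $j$. So $h_j(A,\ell)=w/2$ and $\Pr[j\notin S_0]=1/2$.

Otherwise, fix $s$ and all $m_k,G_k$ with $k\ne j$. Let $V=(u_{j,s+2},\dots,u_{j,s+K+1})$. Let the side information $E$ consist of $A$, the symbols $u_{j,\le s+1}$, and the symbols $u_{k,\le\ell_k}$ for $k\ne j$. When $\ell_j=s+1+i$, the guess for $V$ induced by $\hat y$ is the logarithmic measurement for $V$, given $E$ and the first $i$ symbols of $V$. If this guess is correct, then $j\in S^A$.

The law of $G_j$ is unchanged by applying a further random invertible map to the $K$ symbols of $V$. So Lemma~\ref{lem:guess} applies, and gives
\[
\sum_{\ell_j=s+1}^{s+K}\Pr[j\notin S^A\mid\ell_j]\le2+\frac{\E_{G_j}H(V|E)}{w}.
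\]
By the chain rule, $H(V|E)=\sum_{\ell_j}H(u_{j,\ell_j+1}|A,u_{\le\ell})$. Divide by $K$ and average over the fixed variables.
\end{proof}

\begin{lemma}\label{lem:bob}
$\Pr[j\in S^B]\le1-\E\,h_j(ACZ,\ell+2\cdot\one-\one_j)/w+2/K$.
\end{lemma}

\begin{proof}
By \eqref{eq:cov}, $\Pr[j\in S^B]$ is the probability that the measurement guesses $e_{j,\ell_j+2}$ incorrectly on $\chi_e\omega\chi_e$, for uniform $e\in\mathcal E$.

Fix $s$ and all $m_k,G_k$ with $k\ne j$. Let $P$ list the symbols $u_{j,\le s+2}$ and the symbols $u_{k,\le\ell_k+2}$ for $k\ne j$. Let $U=(u_{j,s+3},\dots,u_{j,s+K+2})$. Write $\omega'$ for $\omega$ dephased in $P$, and $\omega''$ for $\omega$ dephased in $P$ and $U$. Let $V=(e_{j,s+K+2},\dots,e_{j,s+3})$ be uniform, with side information $\chi_V\omega'\chi_V$ on $YB$.

When $\ell_j=s+K-i$, averaging Bob's ensemble over the entries outside $V$ gives this ensemble with the first $i$ symbols of $V$ set to zero. Any other known value of those symbols gives a unitarily equivalent ensemble. Also, a random invertible map on $U$ acts on $V$ by its inverse transpose, which is again uniform. Lemma~\ref{lem:guess} therefore gives
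\[
\sum_{\ell_j=s+1}^{s+K}\Pr[j\in S^B\mid\ell_j]\le2+\frac{\E_{G_j}H(V|YB)}{w}.
\]

Now $H(V|YB)=Kw+H(\omega')-H(\omega'')$. Copying $P$ from $Y$ into a new register keeps $\Psi^t$ pure and leaves $YB$ in the state $\omega'$. Hence $H(\omega')=H(P,ACZ)$. Likewise $H(\omega'')=H(U,P,ACZ)$. So
\[
H(V|YB)=Kw-H(U|ACZ,P)=\sum_{\ell_j=s+1}^{s+K}\Bigl(w-H(u_{j,\ell_j+2}\,|\,ACZ,u_{\le\ell+2\cdot\one-\one_j})\Bigr).
\]
Divide by $K$ and average.
\end{proof}

\begin{lemma}\label{lem:excl}
$\Pr[j\in S^A\text{ and }j\notin S^B]\le4/q$.
\end{lemma}

\begin{proof}
Record Alice's guess $\hat y$ coherently in a new register, and call the resulting state $\phi$. For the initial label, the guess is the string read from $X$. We first claim that
\begin{equation}\label{eq:false}
\Pr[j\in S^A\text{ and }\hat y_j\ne y_j]\le1/q .
\end{equation}
For the initial label this probability is zero. Otherwise, the joint law of $y$ and $\hat y$ depends on $G_j$ only through its first $\ell_jw$ rows. Given these rows and $\hat y_j\ne y_j$, the vector $G_j(\hat y_j-y_j)$ is uniform among nonzero vectors whose first $\ell_j$ symbols vanish. Its next symbol vanishes with probability at most $1/q$, which proves \eqref{eq:false}.

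Let $P_\in$ project onto the event $j\in S^A$. Let $P_=$ project onto the event that symbol $\ell_j+2$ of $G_j\hat y_j$ equals $u_{j,\ell_j+2}$. Let $M$ be the element of Bob's measurement for the event $j\notin S^B$. It commutes with $P_\in$.

By \eqref{eq:cov}, the $q$ conjugates $\chi_eMe^{0}\chi_e$, with $e$ supported on the entry $(j,\ell_j+2)$ and $e^0=1$, sum to the identity. So each diagonal block of $M$ with respect to $u_{j,\ell_j+2}$ is $1/q$ times the identity. Since $M$ does not act on the guess, $P_=MP_==P_=/q$. For fixed $G$ and $\ell$, the probability in question is therefore
\[
\|M^{1/2}P_\in\phi\|^2\le2\|M^{1/2}P_=P_\in\phi\|^2+2\|(1-P_=)P_\in\phi\|^2\le\frac2q+2\|(1-P_=)P_\in\phi\|^2 .
\]
By \eqref{eq:false}, the last squared norm has expectation at most $1/q$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $J_t=I(y;CZ|A)$, evaluated on $\Psi^t$. Then
\[
\E\,|S_{t-1}\triangle S_t|\le\frac{(1+\delta)J_t}{b}+O\Bigl(\frac{n\log b}{\delta b}\Bigr).
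\]
\end{lemma}

\begin{proof}
We have
\[
\Pr[j\in S^A\triangle S^B]=\Pr[j\notin S^A]+\Pr[j\in S^B]-1+2\Pr[j\in S^A,\ j\notin S^B].
\]
The laws of $\ell$ and $\ell+2\cdot\one-\one_j$ are at total variation distance at most $2/N+1/K\le3/K$. So the three preceding lemmas give
\begin{equation}\label{eq:site}
\Pr[j\in S^A\triangle S^B]\le\frac{\E\,g_j(\ell)}{w}+\frac7K+\frac8q,
\qquad\text{where } g_j(\lambda)=h_j(A,\lambda)-h_j(ACZ,\lambda).
\end{equation}
Define $F(\lambda)=\E_G\,I(u_{\le\lambda};CZ|A)$. Then $0\le F\le J_t$, and the chain rule gives $g_j(\lambda)=F(\lambda+\one_j)-F(\lambda)\ge0$.

Let $\ell'=s\one+m'$, where $m'$ is uniform in $\{0,\dots,K\}^n$. For every $j$, the law of $\ell$ is pointwise at most $(1+1/K)^n$ times the law of $\ell'+\one_1+\dots+\one_{j-1}$. Therefore
\begin{align*}
\sum_j\E\,g_j(\ell)&\le(1+1/K)^n\sum_j\E\,g_j(\ell'+\one_1+\dots+\one_{j-1})\\
&=(1+1/K)^n\,\E\,[F(\ell'+\one)-F(\ell')]\ \le\ (1+1/K)^n\,\frac{J_t}{N}.
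\end{align*}
The equality telescopes over $j$, and the last inequality telescopes over the $N$ values of $s$. Sum \eqref{eq:site} over $j$ and apply \eqref{eq:par}.
\end{proof}

\section{Proof of the main result}

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ with the following property. Let $\delta\in(0,1]$, $r\ge1$, $b\ge2$ and $b\ge c\,n\log b/\delta^2$. Let $D\subseteq\{0,1\}^n$. Let $\Pi$ be an $r$-message protocol such that $QIC(\Pi,\nu)\le I$ for every distribution $\nu$ on inputs whose inner products lie in $D$. Then there is a query algorithm with at most $r+1$ rounds such that, for every $z\in D$, its output is distributed exactly as that of $\Pi$ on $\nu_z$, and its cost is at most
\[
\frac{(1+\delta)I}{b}+\frac{c\,r\,n\log b}{\delta b}.
\]
\end{theorem}

\begin{proof}
Fix a distribution $\mu$ on $D$. Apply Lemma~\ref{lem:sim} with the labels of Section~\ref{sec:cost}, for random $G$ and $\ell$. This gives an exact simulation whose average cost under $\mu$ is bounded by summing Lemma~\ref{lem:step} over the messages. Exchanging the roles of the players gives a second exact simulation, with quantities $J'_t$ in place of $J_t$. We run one of the two at random. An added empty message has $J_t\le2n$ or $J_t'\le2n$. So the average cost is at most
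\begin{equation}\label{eq:avg}
\frac{1+\delta}{b}\sum_{t=1}^r\frac{J_t+J'_t}{2}+O\Bigl(\frac{rn\log b}{\delta b}\Bigr),
\end{equation}
where $t$ now indexes the original messages of $\Pi$.

We compare this with information cost. Neither $J_t$ nor $J'_t$ changes if both players prepare their inputs at the outset. Both constructions then give the same state. It is a run of $\Pi$ on $\nu=\sum_z\mu(z)\nu_z$, purified by $R=ZX\bar Y$, where $\bar Y=YY_0$. Let $A^-$ and $B^-$ be the players' memories in $\Pi$, which exclude these reference registers. Since $Z$ has $n$ qubits, data processing, the chain rule and \eqref{eq:pure} give
\begin{align*}
J_t&\le I(\bar Y;C|XA^-)+2n\le I(\bar Y;C|ZXA^-)+4n,\\
J'_t&\le I(X;C|\bar YB^-)+2n=I(X;C|ZA^-)+2n\le I(ZX;C|A^-)+2n.
\end{align*}
Adding these gives $J_t+J'_t\le I(R;C|A^-)+6n$. Hence the sum in \eqref{eq:avg} is at most $I+3rn$.

For every $\mu$, we have found an exact simulation with at most $r+1$ rounds whose average cost satisfies the claimed bound. The cost vectors in $\mathbb R^D$ of such simulations form a convex set. By the minimax theorem, one of them satisfies the bound on every $z\in D$, up to an arbitrarily small slack. We absorb that slack by enlarging $c$.
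\end{proof}

The condition for $\delta=1$ holds whenever $b\ge c'n\log2n$, for a large enough constant $c'$. This proves Theorem A.

\begin{corollary}\label{cor:comm}
Let $f$ be a nonconstant partial Boolean function on $n$ bits, and let $b\ge c'n\log2n$.
\begin{enumerate}
\item If $f\circ\IP_b$ has a protocol with $r$ messages and $C>0$ qubits, then
\[
Q(f)=O\Bigl(\frac{C+rn\log b}{b}\Bigr)\qquad\text{and}\qquad Q^{p\parallel}(f)=O(r)\ \text{ for }p=\Bigl\lceil\frac{C}{br}\Bigr\rceil .
\]
The same holds with prior-free information cost in place of $C$.
\item If $Q^{p\parallel}(f)=r$, then $f\circ\IP_b$ has a protocol with $2r$ messages and $O(brp)$ qubits.
\item If each message is limited to $\kappa\ge n\log b$ qubits, then the least number of messages needed for $f\circ\IP_b$ is $\Theta(\lceil b/\kappa\rceil\,Q^{p\parallel}(f))$, where $p=\lceil\kappa/b\rceil$.
\end{enumerate}
\end{corollary}

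\begin{proof}
For the first part, Theorem~\ref{thm:main} with $\delta=1$ gives an algorithm with error $1/3$, at most $r+1$ rounds, and cost $W=O((C+rn\log b)/b)$. Since $n\log b=O(b)$, we also have $W=O(rp)$. Apply Lemma~\ref{lem:worst} with $\gamma=1/10$, once with parallelism $1$ and once with parallelism $p$. Then reduce the error by a constant number of repetitions.

The second part is the simulation of \cite{BCW98}. Alice runs the algorithm. For each query she sends $T$ and her blocks in $T$, and Bob applies the phase and returns them.

For the third part, split the messages of this protocol to get the upper bound. For the lower bound, use the first part with $C=r\kappa$. Its first estimate handles $\kappa\le b$, and its second handles $\kappa>b$.
\end{proof}

The last sentence of Theorem B follows from the estimate for $Q(f)$ in the first part.

\section{Low information protocol for $f\circ\IP_b$}

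We now show that the coefficient of $I/b$ in Theorem~\ref{thm:main} is optimal for every $f$.

\begin{lemma}\label{lem:upper}
Suppose that an $r$-round query algorithm solves $f$ with error $\eps$ and cost at most $W$ on its domain. Then $QIC^{2r}(f\circ\IP_b,\eps)\le bW+rn$.
\end{lemma}

\begin{proof}
Alice runs the algorithm and keeps her input. To query $T$, she writes into a fresh register $C$ a copy of $T$ and a copy of her input with the blocks outside $T$ set to zero. She sends $C$ to Bob, who applies the phase $(-1)^{z\cdot T}$ and returns it. Alice then erases $C$.

Fix any distribution on valid inputs, and consider either transmission. Let $A$ and $B$ be the players' memories. The register $C$ holds a function of the computational basis value of $A$. So the state of $AC$ is an isometric image of some state on $A$, and the marginal on $A$ is a pinching of that state. Pinching cannot decrease entropy, so $H(C|A)\le0$. Also $H(C|B)\le H(C)\le n+b\,\E|T|$.

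By \eqref{eq:pure}, each of the two transmissions contributes at most $(n+b\,\E|T|)/2$ to the information cost. Sum over the rounds.
\end{proof}

\begin{theorem}\label{thm:exact}
Fix a function or relation $f$ on $n$ bits and an error $\eps\ge0$. If $r(b)\to\infty$ and $r(b)=o(b/\log b)$, then
\[
\lim_{b\to\infty}\frac{QIC^{r(b)}(f\circ\IP_b,\eps)}{b}=LV_\eps(f).
\]
If $f$ is a partial Boolean function, this limit tends to $\ADV(f)/2$ as $\eps\to0^+$.
\end{theorem}

\begin{proof}
Any fixed algorithm for $f$ has a fixed number of rounds. So Lemma~\ref{lem:upper} shows that the limit superior is at most $LV_\eps(f)$.

Conversely, fix $\delta\in(0,1]$. The algorithm of Theorem~\ref{thm:main} has error at most $\eps$ whenever the protocol does. Hence, for large $b$,
\[
LV_\eps(f)\le(1+\delta)\,\frac{QIC^{r(b)}(f\circ\IP_b,\eps)}{b}+\frac{c\,r(b)\,n\log b}{\delta b}.
\]
Let $b\to\infty$ and then $\delta\to0$. The final assertion follows from Lemma~\ref{lem:adv}.
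\end{proof}

\end{document}
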